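\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{defi}[tm]{Definition}

\newcommand\PP{{\mathbb P}}
\newcommand\Aff{{\mathbb A}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\CC{{\mathbb C}}
\newcommand\OO{{\mathcal O}}
\newcommand\kk{{\mathbf k}}
\newcommand\dd{{\mathbf d}}
\newcommand\eop{\hspace*{\fill}$\Box$}

\title{Divisibility of algebraic cycles\\ on very general complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle

\begin{abstract}
Nori and Totaro have conjectured that a cycle of positive dimension on a very
general, sufficiently ample divisor in a projective manifold is the restriction
of an integral cycle on that manifold. On a complete intersection of large
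multidegree $(d_1,\ldots,d_r)$, the class of every curve should then be divisible
by $d_1\cdots d_r$. By degenerating the ambient manifold to a union of cones, we
prove the numerical form of this divisibility for every projective manifold of
dimension $N$ and every choice of polarizations. It holds exactly for all large
degrees prime to $N!$, and for all large degrees up to a factor depending only on
$N$ and $r$. In characteristic zero, for sufficiently ample polarizations, we
extend it to cycles of every positive dimension. The last section computes, away
from finitely many primes, the defect of the integral Hodge conjecture for curves
on these complete intersections.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro}
In \cite{gh}, Griffiths and Harris have conjectured that every curve on a very
general threefold of degree $d\geq 6$ in $\PP^4$ has degree divisible by $d$.
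In \cite{nori}, Nori has proposed a Lefschetz principle for the Chow groups of
very general complete intersections. Its integral form, due to Totaro and stated
in \cite[Conjecture 3.2.3]{afh}, predicts that $CH^i(X)\to CH^i(Y)$ is an
isomorphism for $i<\dim Y$ when $Y$ is a very general, sufficiently ample divisor
in a projective manifold $X$. For homology classes of curves, the rational version
follows from the Lefschetz theorems when $\dim Y\geq 3$. The problem is thus one of
divisibility. If $Y$ is cut out by divisors in $|d_1L_1|,\ldots,|d_rL_r|$, then a
cycle restricted from $X$ has class divisible by $d_1\cdots d_r$ in $X$, and one
asks whether every curve on $Y$ has this property.

In this note we answer this question up to a constant. Let $X$ have dimension $N$
and let $L_1,\ldots,L_r$ be any ample line bundles. Theorem \ref{main} states that,
if all the $d_i$ are large and $Y$ is very general, then
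\begin{equation}
\label{goal}
d_1\cdots d_r \quad\mbox{divides}\quad K\,(D\cdot C)
\end{equation}
for every curve $C\subseteq Y$ and every divisor $D$ on $X$. Here $K$ is an
explicit integer depending only on $N$ and $r$. Its prime factors are at most $N$,
so it can be omitted when the degrees are prime to $N!$. The degrees may be equal,
and they may be prime. Theorem \ref{higher} treats cycles of any positive
dimension, in characteristic zero and for sufficiently ample $L_i$. Over $\CC$, and
for $\dim Y\geq3$, Corollary \ref{ihc} gives the homological Nori--Totaro statement
for curves after multiplication by an integer independent of the degrees. It also
shows that the integral Hodge conjecture (IHC) fails on $Y$ for every large
multidegree.

Earlier divisibility results in projective space rest on Koll\'ar's degeneration of
a hypersurface to a generic projection \cite{trento}; see also \cite{dhs,totaro}.
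Paulsen \cite{paulsen} has obtained exact divisibility for hypersurfaces in $\PP^N$,
for a set of degrees $d$ of positive density. He needs the prime powers dividing $d$
to be at most of the order of $d^{1/(N-1)}$. Chen \cite[\S2]{chen} has treated
complete intersections in $\PP^N$ of degrees $(N-1)!\,q_i$, with the $q_i$ large and
pairwise coprime, up to a constant. Chen, Church and Zhao \cite{ccz} have proved the
inequality $\deg C\geq d_1\cdots d_r$ in $\PP^N_{\CC}$ for all large degrees.

Statement (\ref{goal}) does not reduce to hypersurfaces in projective space. Treating
one equation at a time gives only the least common multiple of the $d_i$. A finite
projection of $X$ to $\PP^N$ controls only the degree with respect to the
polarization, and not the other classes $D$.

The proof has three steps. We degenerate $X$ so that the class $D$ is carried by
varieties mapping onto a weighted cone. On the cone, a multiple of the hyperplane
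class is a combination of classes pulled back from cones of smaller dimension; by
induction, this reduces us to the class of a pencil. Over a pencil, we specialize the
$r$ equations to norms from $r$ linearly disjoint covers of the line, and this
produces the product of the degrees.

The use of specialization is Koll\'ar's. Norms from a cover of the line have been
used to obstruct multisections by Starr \cite{starr}; for related examples of
Hassett--Tschinkel and Totaro, see \cite{totaro}. The equations in \S\ref{degen}
iterate a construction of Mori \cite{mori}, as in the work of Catanese and Lee
\cite{cl}. The covers in \S\ref{cover} are of the kind used by Bloch and Gieseker
\cite{bg}.

We do not prove the Nori--Totaro conjecture for Chow groups, and our bound on the
degrees is not explicit. We do not know whether $K$ can be removed in characteristic
zero. It cannot be removed in characteristic two (Remark \ref{chartwo}).

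In \S\ref{prel} we fix the notation and prove two lemmas. The theorem on curves
occupies \S\ref{curves}, and its extension to other cycles \S\ref{cycles}. The
Hodge-theoretic consequences are in \S\ref{hodge}.

\section{Specialization and cones}
\label{prel}
This section provides the two tools used in the induction of \S\ref{curves}.

\subsection{Set-up}
\label{setup}
The ground field $\kk$ is uncountable and algebraically closed, of any characteristic
unless we say otherwise. Varieties and curves are integral. ``Very general'' means
outside a countable union of proper closed subsets. We often write line bundles
additively and omit pull-back symbols. We fix:

\smallskip
- integers $N>r\geq 1$;

- a smooth projective variety $X$ of dimension $N$;

- ample line bundles $L_1,\ldots,L_r$ on $X$.

\smallskip
\noindent
For a multidegree $\dd=(d_1,\ldots,d_r)$ we put $\delta=d_1\cdots d_r$. The notation
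$\dd\gg0$ means that every $d_i$ exceeds a bound depending on the objects already
chosen. A very general complete intersection $Y_{\dd}\subseteq X$ is the zero set of
a very general element of $\bigoplus_i H^0(X,d_iL_i)$.

For $2\leq k\leq N$, let $\gamma_k$ be the greatest common divisor of the integers
$b^k-b$ with $2\leq b\leq k$. Define
\begin{equation}
\label{constK}
K_1={\rm lcm}(1,\ldots,N-1)^r,\qquad K_k=\gamma_kK_{k-1},\qquad K=K_N,
\end{equation}
\begin{equation}
\label{constc}
c_1=0,\qquad c_k=k^kc_{k-1}+k+1.
\end{equation}
A prime larger than $k$ cannot divide $\gamma_k$, since $x^{k-1}-1$ would have the $k$
distinct roots $1,\ldots,k$ modulo that prime. Hence every prime factor of $K$ is at
most $N$.

\subsection{Divisible subsets}
\label{spec}
Let $P$ be a projective scheme, and let $\beta$ be a polynomial with integer
coefficients in the Chern classes of vector bundles on $P$, homogeneous of degree
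$l\geq1$. A closed subset $Y\subseteq P$ is {\bf $\beta$-divisible} if $\delta$
divides $\beta\cdot\alpha$ for every $l$-dimensional subvariety $\alpha\subseteq Y$.
This property passes to closed subsets and to finite unions. Until \S\ref{cycles},
$\beta$ is a divisor class.

The following is the standard specialization argument (cf.\ \cite{trento}).

\begin{lm}
\label{special}
Let $B$ be a variety and let ${\mathcal Y}\subseteq P\times B$ be a closed subset. If
the fiber of ${\mathcal Y}$ over one point $b_0\in B(\kk)$ is $\beta$-divisible, then
so is the fiber over a very general point.
\end{lm}
{\em Proof.} Let ${\mathcal H}$ be the Hilbert scheme of $l$-dimensional subschemes of
$P$. The pairs $(\alpha,b)$ with $\alpha$ supported in ${\mathcal Y}_b$ form a closed
subset of ${\mathcal H}\times B$: its complement is the image of an open set under the
flat projection from the universal family. This subset has countably many irreducible
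components, each proper over $B$. Take $b$ outside the images of those which do not
map onto $B$. Every $l$-dimensional subvariety of ${\mathcal Y}_b$ then lies in a
connected flat family with a subscheme supported in ${\mathcal Y}_{b_0}$. The
intersection number with $\beta$ is constant in such a family.
\eop

\subsection{A relation among the projections of a cone}
\label{cones}
Fix an integer $w\geq1$. For $k\geq1$, consider the $k$-dimensional cone
$$
Q_k={\rm Proj}\ \kk[z_1,\ldots,z_k,y],\qquad \deg z_j=1,\quad \deg y=w,
$$
with vertex $o=[0:\cdots:0:1]$. The line bundle $H=\OO(w)$ is ample, and we put
$h=H/w\in{\rm Pic}(Q_k)\otimes\QQ$. The open set $Q_k\setminus o$ is the total space of
$\OO_{\PP^{k-1}}(w)$. On it, $\OO(1)$ is a globally generated line bundle. Note that
$Q_1\simeq\PP^1$, with $H$ of degree one.

\begin{lm}
\label{relation}
Let $k,b\geq2$ and let $S\subseteq Q_k$ be a finite set containing $o$. There is a
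projective birational morphism $\theta:\widetilde Q\to Q_k$, with $\widetilde Q$
normal, which is an isomorphism outside $b^k$ points $p_I\notin S$. There are
effective $\QQ$-Cartier divisors $E_I$ with support $\theta^{-1}(p_I)$ and surjective
morphisms $\psi_0,\psi_I:\widetilde Q\to Q_{k-1}$, sending $\theta^{-1}(o)$ to $o$,
with the following properties. Put $E=\sum_I E_I$.

\noindent
{\rm (i)} $\psi_0^*h=bh-E$ and $\psi_I^*h=h-E_I$. In particular,
\begin{equation}
\label{rel}
\sum_I\psi_I^*H-\psi_0^*H=(b^k-b)H\qquad\mbox{in }{\rm Pic}(\widetilde Q)\otimes\QQ.
\end{equation}
{\rm (ii)} The class $(b+1)h-E$ is ample.

\noindent
{\rm (iii)} Outside $\psi_0^{-1}(o)$, the divisor $E$ is Cartier and
$\psi_0^*\OO(1)\simeq\OO(b)(-E)$. Outside $\psi_I^{-1}(o)$, the divisor $E_I$ is
Cartier and $\psi_I^*\OO(1)\simeq\OO(1)(-E_I)$.

\noindent
{\rm (iv)} If $I'\neq I$, then $\psi_I(E_{I'})$ is a point.
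\end{lm}
{\em Proof.} For $1\leq j\leq b$, choose general linear forms
$u_{1j},\ldots,u_{k-1,j}$ in the variables $z$, and a general form $u_{kj}$ of degree
$w$ in $z,y$. For $I\in\{1,\ldots,b\}^k$, the forms $u_{1I_1},\ldots,u_{kI_k}$ have a
single common zero $p_I\neq o$. After a local trivialization of $\OO(1)$, they give
local coordinates $v_1,\ldots,v_k$ at $p_I$. By generality, $p_I\notin S$ and no other
$u_{ij}$ vanishes at $p_I$.

Let $\theta$ be the weighted blow-up of all the $p_I$, with weights $(1,\ldots,1,w)$ in
these coordinates, and let $E_I$ be its exceptional divisors. Locally, $\theta$
resolves the rational map $[v_1:\cdots:v_k]$ to $Q_{k-1}$, and $E_I$ maps
isomorphically onto $Q_{k-1}$. The ideal $(v_1,\ldots,v_{k-1})^w+(v_k)$ generates the
invertible sheaf $\OO(-wE_I)$. Over the chart $z_i\neq0$ of $Q_{k-1}$, the blow-up is
smooth, with coordinates
$$
v_i,\qquad v_j/v_i\ \ (j\neq i,k),\qquad v_k/v_i^w.
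$$
There $(v_1,\ldots,v_{k-1})$ generates the ideal $(v_i)$ of $E_I$.

Now put
$$
\psi_I=[u_{1I_1}:\cdots:u_{kI_k}],\qquad
\psi_0=\Big[\prod_ju_{1j}:\cdots:\prod_ju_{kj}\Big].
$$
The first map is regular on $Q_k\setminus p_I$, which gives (iv). The entries of the
second vanish simultaneously only at the points $p_I$, where they agree with
$v_1,\ldots,v_k$ up to units. By the local description, these maps are morphisms on
$\widetilde Q$ and satisfy (i) and (iii). Both $\psi_I$ and $\psi_0$ map $E_I$
isomorphically onto $Q_{k-1}$. Thus they are surjective, and $(\theta,\psi_0)$ is
finite. It follows that $h+\psi_0^*h$ is ample, which is (ii).
\eop

\section{The divisibility of curve classes}
\label{curves}

\subsection{Definition of a datum over a cone}
\label{data}
We first prove divisibility on varieties which map onto a cone. The polarizations may
have fractional coefficients over finitely many points of the cone. This freedom is
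what allows us to treat all large degrees.

\begin{defi}
\label{datum}
Let $1\leq k\leq N$. A \underline{datum of level $k$} consists of a normal projective
variety $Z$ of dimension $N$, a surjective morphism $\phi:Z\to Q_k$, a finite set
$S\subseteq Q_k$ containing $o$, and $\QQ$-Cartier $\QQ$-divisors $M_1,\ldots,M_r$ on
$Z$. With $U=\phi^{-1}(Q_k\setminus S)$, we require for every $i$ that:

\noindent
{\rm (a)} $M_i-c_k\phi^*h$ is ample;

\noindent
{\rm (b)} ${M_i}_{|U}$ is an integral Cartier divisor, and
$\OO_U(M_i)\otimes\phi^*\OO(-c_k)$ is generated by its sections over $U$.
\end{defi}

It is important that the numbers $c_k$ do not depend on $w$. Given a datum, put
$$
\Lambda_{\dd}=\bigoplus_{i=1}^rH^0(Z,\OO_Z(\lfloor d_iM_i\rfloor)).
$$
For $f=(f_i)\in\Lambda_{\dd}$, each $f_i$ restricts to a section of the line bundle
$\OO_U(d_iM_i)$. Define
$$
Y(f)=(Z\setminus U)\ \cup\ \{x\in U\mid f_1(x)=\cdots=f_r(x)=0\}.
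$$
These sets are the fibers of a closed subset of $Z\times\Lambda_{\dd}$. By Lemma
\ref{special}, divisibility for one $f$ implies divisibility for very general $f$.

\subsection{A pencil detects the product of the degrees}
\label{pencil}

\begin{lm}
\label{levelone}
For a datum of level $1$, for $\dd\gg0$ and for very general $f\in\Lambda_{\dd}$, the
set $Y(f)$ is $K_1\phi^*H$-divisible.
\end{lm}
{\em Proof.} Choose a coordinate $t$ on $Q_1\simeq\PP^1$ with $o=\infty$ and
$0\notin S$. The fiber $F=\phi^*(0)$ is a projective scheme of dimension $N-1$
contained in $U$. By (b), for each $i$ there are sections
$s_{i0},\ldots,s_{i,N-1}$ of $\OO_F(M_i)$ with no common zero. We regard
$$
s_i=\sum_{j=0}^{N-1}s_{ij}\tau^j
$$
as a section of $\OO_F(M_i)\boxtimes\OO(N-1)$ on $F\times\PP^1$.

Consider the maps
$$
\pi_i:\PP^1\to\PP^1,\qquad \tau\mapsto T=t_i+\frac{\tau^{d_i}}{1+\tau},
$$
with $t_1,\ldots,t_r\in\kk$ general. The map $\pi_i$ has degree $d_i$, and it is
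separable since it has a simple pole. It is totally ramified over $t_i$, and it is
\'etale over $t_j$ for $j\neq i$. The norm of $s_i$ under ${\rm id}_F\times\pi_i$ is a
section of $\OO_F(d_iM_i)\boxtimes\OO(N-1)$. Write it as
$$
G_i=\sum_{j=0}^{N-1}G_{ij}T^j.
$$
Its zero set is the image of the zero set of $s_i$.

Let $C\subseteq F\times\PP^1$ be a curve on which all the $G_i$ vanish. We claim that
\begin{equation}
\label{normdiv}
\delta\quad\mbox{divides}\quad K_1\deg(T:C\to\PP^1).
\end{equation}
We may assume that $T$ is not constant on $C$, so that the degree is $[R:\kk(T)]$,
where $R=\kk(C)$. In an algebraic closure of $R$ there are elements $\tau_i$ with
$\pi_i(\tau_i)=T$ and $s_i(\tau_i)=0$. Since the $s_{ij}$ have no common zero, $s_i$
gives a nonzero polynomial over $R$ of degree at most $N-1$. Hence
$[R(\tau_1,\ldots,\tau_r):R]$ is a product of $r$ positive integers not exceeding
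$N-1$, and it divides $K_1$. On the other hand, $\kk(T,\tau_1,\ldots,\tau_{i-1})$ is
unramified over $t_i$, while $\kk(\tau_i)$ is totally ramified there. Thus
$[\kk(\tau_1,\ldots,\tau_r):\kk(T)]=\delta$. This field is contained in
$R(\tau_1,\ldots,\tau_r)$, and (\ref{normdiv}) follows.

It remains to specialize to the equations $G_i$. By (a), $M_i$ is ample. The sheaves
$\OO_Z(\lfloor dM_i\rfloor)$ are twists of finitely many coherent sheaves by powers of
one ample line bundle. By Serre vanishing,
$H^1(Z,\lfloor d_iM_i\rfloor-N\phi^*H)=0$ for $\dd\gg0$. So each $G_{ij}$ lifts to
$$
g_{ij}\in H^0\big(Z,\lfloor d_iM_i\rfloor-(N-1)\phi^*(\infty)\big).
$$
For $\lambda\in\kk^*$, the sections $f^\lambda_i=\sum_jg_{ij}(t/\lambda)^j$ define an
element $f^\lambda\in\Lambda_{\dd}$.

Let ${\mathcal Y}\subseteq Z\times\PP^1\times\Aff^1$ be the union of $\{T=\infty\}$ and
of the set of triples $(x,T,\lambda)$ with $T\neq\infty$ such that
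$$
\phi(x)=\lambda T,\qquad\mbox{and either }x\notin U\mbox{ or }
\sum_jg_{ij}(x)T^j=0\mbox{ for all }i.
$$
This set is closed. Its fiber over $\lambda=0$ is the union of $Z\times\{\infty\}$ and
of the common zero set of the $G_i$ in $F\times\PP^1$. By (\ref{normdiv}), that fiber is
$\OO_{\PP^1}(K_1)$-divisible. By Lemma \ref{special}, so is the fiber over some
$\lambda\neq0$. The latter contains the graph of $t/\lambda$ on $Y(f^\lambda)$. Hence
$Y(f^\lambda)$ is $K_1\phi^*H$-divisible.
\eop

\subsection{Divisibility for data of any level}
\label{induction}

\begin{pr}
\label{anylevel}
For a datum of level $k$, for $\dd\gg0$ and for very general $f\in\Lambda_{\dd}$, the
set $Y(f)$ is $K_k\phi^*H$-divisible.
\end{pr}
{\em Proof.} We use induction on $k$, starting with Lemma \ref{levelone}. Let $k\geq2$
and fix $b$ with $2\leq b\leq k$. By (\ref{constK}) and Lemma \ref{special}, it is
enough to find one $f$ such that $Y(f)$ is $(b^k-b)K_{k-1}\phi^*H$-divisible.

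Write $c=c_k$, $c'=c_{k-1}$ and $\mu=c'+1$. By (\ref{constc}),
\begin{equation}
\label{room}
c\ \geq\ b^kc'+b+1\ \geq\ b\mu .
\end{equation}
Apply Lemma \ref{relation}, and let $Z^\circ\subseteq Z$ be the complement of the fibers
$\phi^{-1}(p_I)$. Let $Z'$ be the normalization of the closure of $Z^\circ$ in
$Z\times\widetilde Q$, with projections $\pi:Z'\to Z$ and
$\widetilde\phi:Z'\to\widetilde Q$. Then $(\pi,\widetilde\phi)$ is finite,
$\widetilde\phi$ is surjective, and $\pi$ is an isomorphism over $Z^\circ$. Put
$$
M_i'=\pi^*M_i-\mu\,\widetilde\phi^*E .
$$
Let $\psi$ be one of the maps $\psi_0,\psi_I$, and put $\phi'=\psi\circ\widetilde\phi$.
Let $S'\subseteq Q_{k-1}$ consist of $\psi(\theta^{-1}(S))$ and, if $\psi=\psi_I$, of
the points $\psi_I(E_{I'})$ with $I'\neq I$. This set is finite and contains $o$. We
check that $(Z',\phi',S',M'_i)$ is a datum of level $k-1$.

\smallskip
\noindent
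Condition (a). We have
$$
M'_i-c'\phi'^*h=\pi^*(M_i-c\,\phi^*h)+\widetilde\phi^*B,\qquad B=ch-\mu E-c'\psi^*h.
$$
Since $(\pi,\widetilde\phi)$ is finite, it suffices that $B$ be ample. By Lemma
\ref{relation}(i),
$$
B=(c-bc')h-E\qquad\mbox{if }\psi=\psi_0,
$$
$$
B=(c-b^kc')h-E+c'\sum_{I'\neq I}\psi_{I'}^*h\qquad\mbox{if }\psi=\psi_I.
$$
By (\ref{room}) and Lemma \ref{relation}(ii), each is the sum of an ample class and a
nef class.

\smallskip
\noindent
Condition (b). The open set $U'=\phi'^{-1}(Q_{k-1}\setminus S')$ lies over $U$. If
$\psi=\psi_I$, it avoids the preimage of $E_{I'}$ for $I'\neq I$. Put $b'=b$ if
$\psi=\psi_0$, and $b'=1$ otherwise. By Lemma \ref{relation}(iii), $M_i'$ is Cartier on
$U'$, and on $U'$ the bundle $\OO(M'_i)\otimes\phi'^*\OO(-c')$ is isomorphic to
$$
\pi^*\big(\OO(M_i)\otimes\phi^*\OO(-c)\big)\otimes\pi^*\phi^*\OO(c-b'\mu)
\otimes\phi'^*\OO(1).
$$
All three factors are globally generated, the second by (\ref{room}).

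\smallskip
We have constructed $b^k+1$ data of level $k-1$. They have the same variety $Z'$ and
the same divisors $M_i'$, hence the same space of equations $\Lambda'_{\dd}$. For
$\dd\gg0$, a very general $f\in\Lambda'_{\dd}$ satisfies the conclusion of the
proposition for all of them. Since $E$ is effective, we have
$\Lambda'_{\dd}\subseteq\Lambda_{\dd}$ as spaces of $r$-tuples of rational functions.

Let $C\subseteq Y(f)\subseteq Z$ be a curve. If $\phi(C)$ is a point, then
$\phi^*H\cdot C=0$. Otherwise $C$ meets $U\cap Z^\circ$, where $M'_i=M_i$. Its strict
transform $C'\subseteq Z'$ is birational to $C$, and the $f_i$ vanish at the generic
point of $C'$. So $C'$ lies in the set $Y(f)$ of each new datum, and $\delta$ divides
$K_{k-1}(\widetilde\phi^*\psi^*H\cdot C')$ for every $\psi$. By (\ref{rel}), $\delta$
divides $(b^k-b)K_{k-1}(\phi^*H\cdot C)$.
\eop

\subsection{A Galois cover of a hyperplane section}
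\label{cover}
We return to $X$. Fix a very ample line bundle $A$ and a prime $\ell$ different from the
characteristic. Let $V=\{v=0\}\in|A|$ be smooth; it is irreducible since $N\geq2$.
Choose $x_1,\ldots,x_N\in H^0(V,A)$ with no common zero. They define a finite
surjective map $V\to\PP^{N-1}$. Choose a power $q$ of $\ell$ so large that
\begin{equation}
\label{qlarge}
L_i-\frac{c_N+1}{q}\,A\quad\mbox{is ample on $X$ for every }i.
\end{equation}

\begin{lm}
\label{galois}
There are a normal projective variety $W$, a finite Galois cover $\nu:W\to V$ whose
group $G$ is a nontrivial $\ell$-group, and a line bundle $A'$ on $W$, such that:

\noindent
{\rm (i)} $qA'\simeq\nu^*A$, and $A'$ has sections $z_1,\ldots,z_N$ with $z_j^q=x_j$;

\noindent
{\rm (ii)} $\nu^*L_i-c_NA'$ is globally generated for every $i$.
\end{lm}
{\em Proof.} Choose a power $q'$ of $\ell$ such that each $q'(qL_i-c_NA)$ is globally
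generated. For each $i$, choose finitely many nonzero sections generating this bundle
on $V$, and a nonzero rational section $\zeta_i$ of ${L_i}_{|V}$. Write the chosen
sections as $\xi\cdot(\zeta_i^qx_1^{-c_N})^{q'}$, with $\xi\in\kk(V)^*$.

Adjoin to $\kk(V)$ the $qq'$-th roots of all these $\xi$, of the ratios $x_j/x_1$, and of
one function which is not an $\ell$-th power. By Kummer theory the extension is Galois,
with nontrivial $\ell$-group. Let $W$ be the normalization of $V$ in it. The map
$W\to\PP^{N-1}$ lifts rationally through the map which raises the coordinates to the
$q$-th power. The lift is a morphism, because that map is finite and $W$ is normal. Let
$A'$ be the pull-back of $\OO(1)$ by the lift. This gives (i).

The $qq'$-th powers of the rational sections $\xi^{1/qq'}\zeta_iz_1^{-c_N}$ of
$\nu^*L_i-c_NA'$ are regular and have no common zero. By normality, the sections
themselves are regular and have no common zero. This gives (ii).
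\eop

\medskip
Put $a=|G|$ and $e_j=a^{j-1}$ for $j\geq1$. Fix an integer $e_0\geq2$ such that
$e_0\nu^*A$ is very ample, and such that $H^0(X,jA)\to H^0(V,jA)$ is onto for all
$j\geq e_0$.

\begin{lm}
\label{embed}
There are an integer $m\geq1$ and sections $s_j\in H^0(W,e_jA)$, $1\leq j\leq m$, with
$s_j=0$ whenever $e_j<e_0$, which have the following property. For every
$\sigma=(\sigma_j)\in G^m$, the map $(\nu,\sigma_1s_1,\ldots,\sigma_ms_m)$ is a closed
embedding of $W$ in the total space of $\bigoplus_{j=1}^m\OO_V(e_jA)$.
\end{lm}
{\em Proof.} Take a general basis $u_1,\ldots,u_g$ of $H^0(W,e_0A)$. It remains a basis
when each member is moved by an arbitrary element of $G$, since this amounts to the
nonvanishing of finitely many nonzero determinant polynomials. Put $s_j=0$ as long as
$e_j<e_0$. Match the next $Ng$ indices $j$ with the pairs $(i,i')$, where
$1\leq i\leq N$ and $1\leq i'\leq g$, and put $s_j=x_i^{e_j-e_0}u_{i'}$. Let $m$ be the
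last of these indices.

Over the affine open set $\{x_i\neq0\}$ of $V$, the span of the functions
$\sigma_js_j/x_i^{e_j}$ contains $H^0(W,e_0A)/x_i^{e_0}$. By very ampleness, these
functions generate the coordinate ring of $\{x_i\neq0\}\subseteq W$.
\eop

\subsection{The degeneration of $X$ to a union of cones}
\label{degen}

\begin{pr}
\label{primepower}
Put $e=e_{m+1}=a^m$, which is a power of $\ell$. For $\dd\gg0$, a very general
$Y_{\dd}$ is $eKA$-divisible.
\end{pr}
{\em Proof.} The coefficients of the polynomial $\prod_{g\in G}(T-g\,s_j)$ are
$G$-invariant, so they are sections of multiples of $e_jA$ on $V=W/G$. If
$e_j\geq e_0$, lift them to $X$ to obtain a monic polynomial $\chi_j(T)$ of degree $a$.
If $e_j<e_0$, put $\chi_j(T)=T^a$. In particular, $\chi_1(T)=T^a$.

\smallskip
\noindent
{\em The family.}
For $1\leq j\leq m+1$, let $P_j\to X$ be the $\PP^1$-bundle obtained by adding a section
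at infinity to the total space of $e_jA$. Let $T_j$ be its tautological coordinate,
with values in $e_jA$. Put
$$
P=P_1\times_X\cdots\times_XP_{m+1},\qquad D_0=\{T_{m+1}=0\},\qquad
D_\infty=\{T_{m+1}=\infty\}.
$$
Let ${\mathcal X}\subseteq P\times\Aff^1$ be the locus where all the $T_j$ are finite and
\begin{equation}
\label{family}
T_1=v,\qquad \chi_j(T_j)=\lambda\,T_{j+1}\quad(1\leq j\leq m).
\end{equation}
As the $\chi_j$ are monic, ${\mathcal X}$ is finite over
$(P_{m+1}\setminus\infty)\times\Aff^1$. Hence it is closed in
$(P\setminus D_\infty)\times\Aff^1$. For $\lambda\neq0$, the equations determine the
$T_j$ successively as global sections on $X$. Thus ${\mathcal X}_\lambda\simeq X$, and
$\OO(D_0)$ restricts to $eA$ on it.

\smallskip
\noindent
{\em The special fiber.}
Let $Z=W\times_XP_{m+1}$, let $\Delta\subseteq Z$ be the section at infinity, and let
$U=Z\setminus\Delta$. For $\sigma\in G^m$, the formulas $T_j=\sigma_js_j$, $j\leq m$,
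define a map $\iota_\sigma:Z\to P$. It is a closed embedding by Lemma \ref{embed}. For
$\lambda=0$, the equations (\ref{family}) say that $v=0$ and that $T_j$ is a root of
$\chi_j$ for $j\leq m$. Therefore, as sets,
\begin{equation}
\label{specialfiber}
{\mathcal X}_0=\bigcup_{\sigma\in G^m}\iota_\sigma(U).
\end{equation}

Put $w=qe$, so that $eA\simeq wA'$ on $W$. The map
$$
\phi=[z_1:\cdots:z_N:T_{m+1}]:Z\longrightarrow Q_N
$$
is a surjective morphism. We have $\phi^{-1}(o)=\Delta$ and
$\phi^*H\sim\iota_\sigma^*D_0\sim eA+\Delta$. Let
$$
\varepsilon=\frac{c_N+1}{w},\qquad M_i=L_i+\varepsilon\Delta,\qquad S=\{o\},
$$
where $L_i$ stands for a Cartier divisor representing its pull-back to $Z$. Then
$$
M_i-c_N\phi^*h=\Big(L_i-\frac{c_N+1}{q}A\Big)+\phi^*h .
$$
This class is ample by (\ref{qlarge}), since $Z\to X\times Q_N$ is finite. On $U$, the
bundle $\OO(M_i)\otimes\phi^*\OO(-c_N)$ is the pull-back of $\nu^*L_i-c_NA'$, which is
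globally generated. So we have a datum of level $N$. Its space of equations is
$$
\Lambda_{\dd}=\bigoplus_i\ \bigoplus_{0\leq\kappa\leq\varepsilon d_i}
H^0(W,d_iL_i-\kappa eA)\,T_{m+1}^{\kappa}.
$$

\smallskip
\noindent
{\em Lifting the equations.}
Let $J$ range over $\{0,\ldots,a-1\}^m$, and put $|J|=\sum_je_jJ_j$ and
$T^J=\prod_jT_j^{J_j}$. Consider
$$
\Theta_{\dd}=\bigoplus_i\ \bigoplus_{0\leq\kappa\leq\varepsilon d_i}\ \bigoplus_J\
H^0\big(X,d_iL_i-(\kappa e+|J|)A\big)\,T^JT_{m+1}^{\kappa}.
$$
Its elements are $r$-tuples of sections of the bundles $d_iL_i$ on the open subset of $P$
where all the $T_j$ are finite. We claim that
$\iota_\sigma^*:\Theta_{\dd}\to\Lambda_{\dd}$ is onto for every $\sigma$, once
$\dd\gg0$.

Since $\chi_j(\sigma_js_j)=0$, Lemma \ref{embed} shows that the monomials $T^J$ give a
surjection of sheaves on $X$,
$$
\bigoplus_J\OO_X(-|J|A)\longrightarrow\nu_*\OO_W .
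$$
Let ${\mathcal K}_\sigma$ be its kernel. It suffices to have
$$
H^1\big(X,{\mathcal K}_\sigma\otimes\OO(d_iL_i-\kappa eA)\big)=0,\qquad
0\leq\kappa\leq\varepsilon d_i .
$$
Fujita's vanishing theorem \cite{fujita}, valid in any characteristic, provides an
integer $d'$ such that $H^1(X,{\mathcal K}_\sigma\otimes\OO(d'L_i+B))=0$ for all nef line
bundles $B$, and for all $i$ and $\sigma$. By (\ref{qlarge}), $L_i-\varepsilon eA$ is
ample. Hence
$$
(d_i-d')L_i-\kappa eA=\big(d_i(L_i-\varepsilon eA)-d'L_i\big)+(\varepsilon d_i-\kappa)eA
$$
is nef for large $d_i$ and all $\kappa\leq\varepsilon d_i$. This proves the claim.

\smallskip
\noindent
{\em Conclusion.}
By the claim and Proposition \ref{anylevel}, for $\dd\gg0$ there is
$\Phi\in\Theta_{\dd}$ such that all the sets $Y(\iota_\sigma^*\Phi)$ are
$K\phi^*H$-divisible. The set
$$
{\mathcal Y}=(D_\infty\times\Aff^1)\ \cup\ ({\mathcal X}\cap\{\Phi=0\})
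$$
is closed in $P\times\Aff^1$. By (\ref{specialfiber}), its fiber over $0$ is the union of
$D_\infty$ and of the sets $\iota_\sigma(Y(\iota_\sigma^*\Phi))$. This fiber is
$KD_0$-divisible, because $D_0\cap D_\infty=\emptyset$ and the $\iota_\sigma$ are closed
embeddings. By Lemma \ref{special}, so is the fiber over some $\lambda\neq0$. The
restriction of $\Phi$ to ${\mathcal X}_\lambda\simeq X$ is then an element of
$\bigoplus_iH^0(X,d_iL_i)$ whose zero set is $eKA$-divisible. One more application of
Lemma \ref{special} ends the proof.
\eop

\subsection{The product of the degrees divides every curve class}
\label{mainsec}

\begin{tm}
\label{main}
Let $X$ be a smooth projective variety of dimension $N$ and let $L_1,\ldots,L_r$ be ample
line bundles, with $1\leq r<N$. Let $K$ be the integer {\rm (\ref{constK})}. There is an
integer $d_0$ with the following property. If $d_1,\ldots,d_r\geq d_0$ and $Y_{\dd}$ is
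very general, then
$$
d_1\cdots d_r\quad\mbox{divides}\quad K\,(D\cdot C)
$$
for every curve $C\subseteq Y_{\dd}$ and every divisor $D$ on $X$. If the $d_i$ are also
prime to $N!$, then $d_1\cdots d_r$ divides $D\cdot C$.
\end{tm}
{\em Proof.} The group of divisors modulo numerical equivalence is generated by finitely
many very ample classes. So it is enough to treat one very ample class $A$. Apply
Proposition \ref{primepower} with two different primes $\ell$. We obtain coprime
integers $e,e'$ such that, for $\dd\gg0$, a very general $Y_{\dd}$ is both
$eKA$-divisible and $e'KA$-divisible. It is therefore $KA$-divisible. The last assertion
holds because the prime factors of $K$ are at most $N$.
\eop

\medskip
Cutting a subvariety with general hyperplanes gives the following.

\begin{cor}
\label{projective}
Let $Y\subseteq\PP^N$ be a very general complete intersection of multidegree $\dd\gg0$, and
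let $\alpha\subseteq Y$ be a subvariety of positive dimension. Then $\deg Y$ divides
$K\deg\alpha$. If the $d_i$ are prime to $N!$, then $\deg Y$ divides $\deg\alpha$.
\end{cor}

\begin{rmk}
\label{chartwo}
{\rm
In arbitrary characteristic, some constant is necessary. Let $\kk$ have characteristic
two, let $Y\subseteq\PP^4$ be any smooth hypersurface of even degree $d$, and let
${\rm Fr}$ be its absolute Frobenius. Then ${\mathcal E}={\rm Fr}_*\OO_Y$ is a vector
bundle of rank $8$. The powers of the ideal of the diagonal filter
${\rm Fr}^*{\mathcal E}$, with graded pieces $\Omega^j_Y$, $0\leq j\leq3$. By the
splitting principle,
$$
c_2({\rm Fr}^*{\mathcal E})=6c_1(Y)^2+2c_2(Y).
$$
Since ${\rm Fr}^*$ multiplies cycles of codimension two by $4$, the one-cycle
$c_2({\mathcal E})$ has degree
$$
\frac d2\,\big(3(5-d)^2+d^2-5d+10\big).
$$
This is an odd multiple of $d/2$. So $Y$ contains a curve whose degree is not divisible
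by $d$.
}
\end{rmk}

\section{Cycles of higher dimension}
\label{cycles}
Theorem \ref{main} controls the intersection of any subvariety of $Y_{\dd}$ of positive
dimension with a product of divisors. To reach the other algebraic classes of $X$, we
break $X$ into pieces on which they become polynomials in divisors. This requires more
positivity from the $L_i$.

\begin{tm}
\label{higher}
Assume that $\kk$ has characteristic zero. There is an ample line bundle $L_0$ on $X$ with
the following property. If every $L_i-L_0$ is nef, if $\dd\gg0$ and if $Y_{\dd}$ is very
general, then
$$
d_1\cdots d_r\quad\mbox{divides}\quad (l-1)!\,K\,(\eta\cdot\alpha)
$$
for every $l\geq1$, every $l$-dimensional subvariety $\alpha\subseteq Y_{\dd}$ and every
cycle $\eta$ of codimension $l$ on $X$.
\end{tm}
{\em Proof.} Cycles modulo numerical equivalence form a finitely generated group. For a
subvariety $\eta$ of codimension $l$, we have
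$c_l(\OO_\eta)=(-1)^{l-1}(l-1)!\,[\eta]$ by \cite[Example 15.3.1]{fulton}, and $\OO_\eta$
has a finite locally free resolution. So it is enough to prove $K\beta$-divisibility for
one integral polynomial $\beta$, of degree $l$, in the Chern classes of finitely many
vector bundles ${\mathcal E}_j$.

Consider morphisms $g:X'\to X$, with $X'$ a smooth projective variety of dimension $N$.
Call $X'$ {\em admissible} if it carries an ample line bundle $L_0$ such that, for all
$L_1,\ldots,L_r$ on $X'$ with $L_i-L_0$ nef and for $\dd\gg0$, a very general complete
intersection in $X'$ is $Kg^*\beta$-divisible. We show that every $X'$ is admissible.

\smallskip
\noindent
1) If every $g^*{\mathcal E}_j$ has a filtration with line bundle quotients, then $X'$ is
admissible. Indeed, $g^*\beta$ is then an integral polynomial in divisors. So
$g^*\beta\cdot\alpha$ is an integral combination of numbers $D\cdot C$ with
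$C\subseteq\alpha$, and Theorem \ref{main} applies.

\smallskip
\noindent
2) Let $B\subsetneq X'$ be a smooth subvariety, and let $P$ be the blow-up of
$X'\times\PP^1$ along $B\times\{0\}$. The fiber of $P$ over $0$ is $X_1\cup X_2$, where
$X_1$ is the blow-up of $X'$ along $B$ and $X_2$ is the exceptional divisor. We claim that
if $X_1$ and $X_2$ are admissible, then so is $X'$.

Let $L_0^{(1)}$ and $L_0^{(2)}$ be the line bundles given by admissibility. The divisor
$-X_2$ is ample relative to $X'\times\PP^1$. Choose $\mu>0$ such that
$-\mu X_2-L_0^{(j)}$, restricted to $X_j$, is ample relative to $X'$ for $j=1,2$. Then
choose $L_0$ ample on $X'$ such that $L_0-\mu X_2-L_0^{(j)}$ is nef on $X_j$ for $j=1,2$.

Suppose that $L_i-L_0$ is nef. Then $M_i=L_i-\mu X_2$ is ample on every fiber of
$P\to\PP^1$, and $M_i-L_0^{(j)}$ is nef on $X_j$. By Serre vanishing, for $\dd\gg0$ the
sections of $d_iM_i$ on the preimage of $\Aff^1$ restrict onto $H^0(X_j,d_iM_i)$ for each
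$j$. Choose a finite-dimensional space of $r$-tuples of such sections on which both
restriction maps are onto. The zero set of a very general element of this space has
$Kg^*\beta$-divisible fiber over $0$. By Lemma \ref{special}, the same holds over some
point of $\Aff^1\setminus0$. There the fiber of $P$ is $X'$, and $M_i$ restricts to $L_i$.
A second application of Lemma \ref{special} proves the claim.

\smallskip
\noindent
3) We conclude by induction on $\dim g(X')$. If this dimension is zero, we are in case 1).
Otherwise, trivialize the ${\mathcal E}_j$ on a dense open set $O\subseteq g(X')$. Over
$g^{-1}(O)$, this gives a section of the fiber product of their full flag bundles. By
Hironaka's elimination of indeterminacy \cite{hironaka}, the section extends after a
sequence of blow-ups along smooth irreducible centers lying over $g(X')\setminus O$. The
last variety in the sequence is admissible by 1). At each stage, the variety $X_2$ of 2)
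maps into $g(X')\setminus O$, so it is admissible by induction. Applying 2) to the
blow-ups in reverse order, we find that $X'$ is admissible.
\eop

\section{Relation between divisibility and the IHC}
\label{hodge}
Let $\kk=\CC$ and assume that $n=N-r\geq3$. The $L_i$ are again arbitrary ample line
bundles. For a projective manifold $Y$, let ${\rm Hdg}_2(Y)\subseteq H_2(Y,\ZZ)$ be the
group of integral Hodge classes, torsion included. Let ${\rm Alg}_2(Y)$ be the subgroup
generated by curves. The IHC for curves on $Y$ asserts that the two groups are equal. Let
$\rho$ be the Picard number of $X$.

\begin{cor}
\label{ihc}
There is a positive integer $m$, depending only on $X$ and the $L_i$, such that for
$\dd\gg0$ a very general $Y=Y_{\dd}$ has the following properties.

\noindent
{\rm (i)} For every curve $C\subseteq Y$, the class $m[C]\in H_2(Y,\ZZ)$ is the class of the
restriction of an integral algebraic cycle on $X$.

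\noindent
{\rm (ii)} There is an isomorphism
$$
\big({\rm Hdg}_2(Y)/{\rm Alg}_2(Y)\big)\otimes\ZZ[1/m]\ \simeq\
\big(\ZZ/d_1\cdots d_r\ZZ\big)^{\rho}\otimes\ZZ[1/m].
$$
{\rm (iii)} The IHC for curves fails on $Y$.
\end{cor}
{\em Proof.} For $\dd\gg0$, the variety $Y$ is smooth. By Weak Lefschetz we may identify
$H_2(Y,\ZZ)$ with $H_2(X,\ZZ)$, and ${\rm Hdg}_2(Y)$ with ${\rm Hdg}_2(X)$. By Hard
Lefschetz and the theorem on $(1,1)$-classes, the last group has rank $\rho$.

Fix an ample class $A$, and let $N^1(X)$ be the group of divisors modulo numerical
equivalence. The form
$$
(D,D')\longmapsto L_1\cdots L_r\cdot A^{n-2}\cdot D\cdot D'
$$
on $N^1(X)$ is nondegenerate. To see this, restrict to a smooth surface cut out by
multiples of the $L_i$ and of $A$, and use Weak Lefschetz and the Hodge Index Theorem. Put
$$
\Gamma=\{L_1\cdots L_r\cdot A^{n-2}\cdot D\mid D\in{\rm Pic}(X)\}\subseteq{\rm Hdg}_2(X).
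$$
Under the intersection map ${\rm Hdg}_2(X)\to{\rm Hom}(N^1(X),\ZZ)$, the image of $\Gamma$
has finite index, say $m_1$. Comparing ranks, we see that the kernel of this map is finite,
say of order $m_2$. Let $m=Km_1m_2$.

The elements of $\delta\Gamma$ are the classes of the restrictions to $Y$ of the cycles
$A^{n-2}\cdot D$. Let $C\subseteq Y$ be a curve. By Theorem \ref{main}, the image of $K[C]$
in ${\rm Hom}(N^1(X),\ZZ)$ is divisible by $\delta$. So $m_1K[C]$ has the same image as an
element of $\delta\Gamma$, and therefore $m[C]\in\delta\Gamma$. This proves (i).

We now have $\delta\Gamma\subseteq{\rm Alg}_2(Y)$ and
$m\,{\rm Alg}_2(Y)\subseteq\delta\Gamma$. After $m$ is inverted, $\Gamma$ coincides with
${\rm Hdg}_2(X)$ and is free of rank $\rho$. This proves (ii).

Finally, $A^{N-1}$ defines a class in ${\rm Hdg}_2(Y)$ whose intersection with $A$ is
$A^N>0$. By Theorem \ref{main}, this class is not in ${\rm Alg}_2(Y)$ once
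$\delta>K\,A^N$. This proves (iii).
\eop

\end{document}
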